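\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Rind}{R_{\mathrm{ind}}}
\newcommand{\Tr}{\mathrm{Tr}}

\begin{document}

\title{\textbf{Induced Ramsey Numbers against a Fixed Graph Are Polynomial}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the induced Ramsey number of a graph on $k$ vertices against a graph on $n$ vertices is at most $(8n)^{122k}$. This confirms a 1998 conjecture of Kohayakawa, Pr\"omel and R\"odl, with an exponent of the optimal order. The host graphs are explicit, and the same argument shows that Paley graphs of order $2^{O(k)}$ are induced Ramsey graphs for all graphs on $k$ vertices.
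\end{abstract}

\section{Introduction}

This paper is concerned with the size of graphs that contain prescribed monochromatic induced subgraphs however their edges are colored. Our main interest is the off-diagonal case, in which one target graph is small and the other is large and arbitrary.

All graphs are finite and simple, and a coloring is a coloring of the edges unless we say otherwise. Let $\Lambda$ be a spanning subgraph of a host graph $\Gamma$. A \emph{$\Gamma$-induced copy of $G$ in $\Lambda$} is an induced subgraph of $\Gamma$ that is isomorphic to $G$ and has all of its edges in $\Lambda$. If $\Lambda$ is a color class, we speak of an induced copy in that color.

\begin{definition}
The induced Ramsey number $\Rind(G_1,\dots,G_r)$ is the least order of a graph $\Gamma$ such that every coloring of $\Gamma$ with the colors $1,\dots,r$ contains, for some $c$, an induced copy of $G_c$ in color $c$.
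\end{definition}

For complete graphs this is the ordinary Ramsey number. In general a suitable host has to be found, and our hosts will be close to a constant in the cut norm of Frieze and Kannan \cite{FK}. We write $A_\Gamma$ for the adjacency matrix of $\Gamma$.

\begin{definition}
Let $V$ be a set of size $N$. The cut norm of a kernel $W\colon V\times V\to\R$ is
\[
\|W\|_\square=\frac1{N^2}\max_{S,T\subseteq V}\Big|\sum_{x\in S,\,y\in T}W(x,y)\Big|.
\]
A graph $\Gamma$ on $V$ is $(p,\lambda)$-quasirandom if $\|A_\Gamma-p\|_\square\le\lambda$ and $N\ge1/\lambda$.
\end{definition}

\subsection{Previous work}

Induced Ramsey numbers are finite by results of Deuber \cite{D}, Erd\H{o}s, Hajnal and P\'osa \cite{EHP}, and R\"odl \cite{Ro}. Kohayakawa, Pr\"omel and R\"odl obtained the following general bound with a random host built on the lines of a projective plane.

\begin{theorem}\cite{KPR}\label{thm:KPR}
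There is a constant $C$ such that $\Rind(G,H)\le n^{Ck\log\chi(H)}$ whenever $G$ has $k$ vertices, $H$ has $n\ge k$ vertices, and $\chi(H)\ge2$.
\end{theorem}

For fixed $G$ this is $n^{O(\log n)}$, whereas the ordinary Ramsey number is polynomial in $n$ by the bound of Erd\H{o}s and Szekeres \cite{ES}. The authors of \cite{KPR} proved polynomial bounds for special graphs $G$, among them trees, and conjectured that no restriction on $G$ is needed.

\begin{conjecture}\cite{KPR}\label{conj}
For every graph $G$ there is a constant $f(G)$ such that $\Rind(G,H)\le n^{f(G)}$ for every graph $H$ on $n\ge2$ vertices.
\end{conjecture}

Later work concentrated on the diagonal case, where Erd\H{o}s had conjectured an exponential bound. For $G=H$, Theorem \ref{thm:KPR} gives $2^{O(k\log^2k)}$. Fox and Sudakov \cite{FS} showed that every sufficiently quasirandom graph attains this bound, so that Paley graphs can serve as explicit hosts. Conlon, Fox and Sudakov \cite{CFS} improved the bound to $2^{O(k\log k)}$, again with quasirandom hosts. The conjecture of Erd\H{o}s was proved by Arag\~ao, Campos, Dahia, Filipe and Marciano.

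\begin{theorem}\cite{ACDFM}\label{thm:ACDFM}
There is a constant $C$ such that for $r\ge2$ colors and every graph $G$ on $k$ vertices we have $\Rind(G,\dots,G)\le r^{Crk}$.
\end{theorem}

Their proof uses hypergraph containers and a random host. For a fixed $G$ and an $n$-vertex $H$ their theorem gives $2^{O(n)}$. To our knowledge, Conjecture \ref{conj} has remained open, and no explicit host of exponential order has been given in the diagonal case.

\subsection{Our contribution}

We prove Conjecture \ref{conj} by removing the factor $\log\chi(H)$ from Theorem \ref{thm:KPR}. The small graph may also be given several colors.

\begin{theorem}\label{thm:main}
Let $k\ge2$ and $r\ge1$, and let $H$ be a graph on $n\ge1$ vertices. There is an explicit graph $\Gamma$ on at most $(64rn^2)^{61rk}$ vertices with the following property. In every coloring of $\Gamma$ with the colors $0,1,\dots,r$, either there is an induced copy of $H$ in color $0$, or one of the other colors contains an induced copy of every graph on $k$ vertices. In particular, every graph $G$ on $k$ vertices satisfies
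\[
\Rind(G,H)\le(8n)^{122k}.
\]
\end{theorem}

The linear dependence of the exponent on $k$ cannot be improved, since Spencer \cite{Sp} proved $\Rind(K_k,K_n)\ge c_k(n/\log n)^{(k+1)/2}$ for $k\ge3$. Adjacency in our host is decided by a few operations in a finite field and one query to $H$.

The method also shows that quasirandomness alone is enough for Theorem \ref{thm:ACDFM}. This removes the logarithm from the exponent in the explicit bound of \cite{CFS}.

\begin{theorem}\label{thm:paley}
Let $k\ge2$ and $r\ge1$, and let $\Gamma$ be $(1/2,(8r)^{-14rk})$-quasirandom. In every $r$-coloring of $\Gamma$, some color contains an induced copy of every graph on $k$ vertices. This applies to every Paley graph of order at least $(8r)^{28rk}$.
\end{theorem}

Our argument has a parallel in the work of Karpinski and Mark\'o \cite{KM} on nondeterministic parameter testing. They face the difficulty that a kernel of small cut norm need not stay small when it is multiplied by a function derived from an edge coloring. Their solution is to arrange that the multiplier is a step function, that is, it depends only on a coloring of the nodes. They achieve this by regularizing the edge coloring just far enough to withstand the competing partitions that occur in the error term.

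We have the same difficulty, with the centered non-adjacency matrix of the host as the kernel and a color class as the source of the multiplier. The regularity lemma of \cite{KM} produces doubly exponentially many classes, which is too many for our bounds. We obtain node colorings by fixing all but two vertices of a copy. The object that we regularize is the graph being counted: we enlarge $G$ so that none of the competing subgraphs in the error term is too frequent. The error in the counting lemma then becomes relative, and a cut norm of $2^{-O(k)}$ is enough to control densities as small as $2^{-O(k^2)}$.

The host is defined through a colored complete digraph, in the way that a graph arises from its certificate in \cite{LV,KM}. It is an algebraic version of the construction that places blow-ups of $H$ on the lines of a plane, which is due to Brown and R\"odl \cite{BR} and was used in \cite{KPR}.

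\subsection{Outline of the paper}

Section \ref{sec:count} contains the regularization step and the counting lemma with relative error. In Section \ref{sec:main} we construct the host and prove Theorem \ref{thm:main}. Section \ref{sec:diag} treats the diagonal case, and Section \ref{sec:further} lists the questions that remain.

\section{Stable graphs and a counting lemma}\label{sec:count}

Throughout, $\Gamma$ is a graph on a set $V$ of size $N$, and $\Lambda$ is a spanning subgraph of $\Gamma$. Expectations are over independent uniform elements of $V$. The homomorphism density of a graph $F$ in $\Lambda$ is
\[
t(F,\Lambda)=\E\prod_{uv\in E(F)}A_\Lambda(x_u,x_v),
\]
and it equals $1$ if $F$ has no vertices. No condition is imposed on the non-edges of $F$, so deleting edges of $F$ cannot decrease $t(F,\Lambda)$.

We start with the standard fact that the cut norm tolerates weights on the nodes.

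\begin{lemma}\label{lem:node}
For every kernel $W$ and all functions $a,b\colon V\to[0,M]$ we have
\[
|\E\,a(x)b(y)W(x,y)|\le M^2\|W\|_\square.
\]
\end{lemma}

\begin{proof}
Write $a=\int_0^M\mathbf 1_{\{a>z\}}\,dz$, do the same for $b$, and apply the definition of the cut norm to each pair of level sets.
\end{proof}

The following notion takes the place of a regular partition.

\begin{definition}
Let $L\ge1$. A graph $F$ is $L$-stable in $\Lambda$ if $t(F,\Lambda)>0$ and
\[
t(F[S],\Lambda)\le L^{|V(F)\setminus S|}\,t(F,\Lambda)\qquad\text{for every }S\subseteq V(F).
\]
\end{definition}

A stable subgraph can be found by maximizing a weighted count, just as one extracts a spread family from a set system, see for example \cite{ALWZ}. The maximizer may, however, omit vertices of the graph that we want to embed. We prevent this by supplying spare vertices that are adjacent to everything. Let $G\vee K_j$ denote the graph obtained from disjoint copies of $G$ and $K_j$ by adding all edges between them.

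\begin{lemma}\label{lem:stable}
Let $G$ be a graph on $k$ vertices, let $0<\alpha<1$, and suppose that $t(K_{2k},\Lambda)\ge\alpha^{2k}$. Then $G\vee K_j$ is $\alpha^{-2}$-stable in $\Lambda$ for some $0\le j\le k$.
\end{lemma}

\begin{proof}
Put $L=\alpha^{-2}>1$ and $G^*=G\vee K_k$. For $S\subseteq V(G^*)$ define
\[
\Phi(S)=L^{|S|}\,t(G^*[S],\Lambda).
\]
Among the sets that maximize $\Phi$, let $S$ be one that contains as many vertices of $G$ as possible. Since $G^*$ is a spanning subgraph of $K_{2k}$,
\[
L^{|S|}\ge\Phi(S)\ge\Phi(V(G^*))\ge L^{2k}\alpha^{2k}=L^k.
\]
Hence $|S|\ge k$ and $t(G^*[S],\Lambda)>0$.

Suppose that some $v\in V(G)$ is missing from $S$. As $|S|\ge k$, the set $S$ then contains a vertex $w$ of the added clique. Let $S'=(S\setminus\{w\})\cup\{v\}$. The vertex $w$ is adjacent to all other vertices of $G^*$, so $G^*[S']$ is isomorphic to a spanning subgraph of $G^*[S]$. Therefore $\Phi(S')\ge\Phi(S)$, which contradicts the choice of $S$.

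It follows that $G^*[S]=G\vee K_j$ for some $j$. The inequalities $\Phi(T)\le\Phi(S)$ for $T\subseteq S$ say precisely that this graph is $L$-stable.
\end{proof}

Next we show that, for a stable graph, each non-edge can be imposed at the expected cost of a factor $1-p$. Note that the hypothesis on $\lambda$ does not involve $t(F,\Lambda)$.

\begin{lemma}\label{lem:count}
Let $k\ge2$, and let $F$ be $L$-stable in $\Lambda$. Suppose that all non-edges of $F$ lie inside a set of $k$ vertices. If $\Gamma$ is $(p,\lambda)$-quasirandom with $0\le p\le1/2$ and
\[
\lambda\le\frac1{k^24^kL^2},
\]
then $\Lambda$ contains a $\Gamma$-induced copy of $F$.
\end{lemma}

\begin{proof}
Let $B(x,y)=1/(1-p)$ if $x$ and $y$ are distinct and non-adjacent in $\Gamma$, and let $B(x,y)=0$ otherwise. Then $B-1=(p-A_\Gamma-I)/(1-p)$, where $I$ is the identity matrix. Hence
\begin{equation}\label{eq:B}
0\le B\le2\qquad\text{and}\qquad\|B-1\|_\square\le2(\lambda+1/N)\le4\lambda.
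\end{equation}
For $S\subseteq V(F)$ and a set $D$ of non-edges of $F[S]$ put
\[
Z(S,D)=\E\prod_{uv\in E(F[S])}A_\Lambda(x_u,x_v)\prod_{uv\in D}B(x_u,x_v),
\qquad
M(S)=L^{|V(F)\setminus S|}\,t(F,\Lambda).
\]
Stability says that $Z(S,\emptyset)\le M(S)$. We prove by induction on $|S|$ that
\begin{equation}\label{eq:induction}
|Z(S,D)-Z(S,\emptyset)|\le M(S)/4\qquad\text{for every }D.
\end{equation}
Observe that \eqref{eq:induction} implies $Z(S,D)\le2M(S)$.

If $|S|\le1$, then $D$ is empty and there is nothing to prove. Let $|S|\ge2$, and let $ij$ be a non-edge of $F[S]$ that is not in $D$. Put $S'=S\setminus\{i,j\}$, and let $D'$ consist of the pairs of $D$ that lie inside $S'$. No factor in the product defining $Z(S,D)$ involves both $x_i$ and $x_j$. Therefore, once $x'=(x_u)_{u\in S'}$ is fixed, this product takes the form
\[
g(x')\,a_{x'}(x_i)\,b_{x'}(x_j),
\]
where $g\ge0$ is the product defining $Z(S',D')$. Each of $a_{x'}$ and $b_{x'}$ is a product of factors $A_\Lambda$ and at most $k-2$ factors $B$, so its values lie in $[0,2^{k-2}]$. By Lemma \ref{lem:node}, \eqref{eq:B} and the induction hypothesis for $S'$,
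\begin{align*}
|Z(S,D\cup\{ij\})-Z(S,D)|
&\le\E_{x'}\,g(x')\,\big|\E_{x_i,x_j}\,a_{x'}(x_i)b_{x'}(x_j)(B(x_i,x_j)-1)\big|\\
&\le4^{k-1}\lambda\,Z(S',D')\\
&\le2\cdot4^{k-1}\lambda L^2M(S).
\end{align*}
Every admissible $D$ is reached from the empty set by adding at most $k^2/2$ pairs. The total change is thus at most $k^24^{k-1}\lambda L^2M(S)\le M(S)/4$, which proves \eqref{eq:induction}.

Now let $S=V(F)$ and let $D$ be the set of all non-edges of $F$. Then \eqref{eq:induction} gives $Z(S,D)\ge\frac34t(F,\Lambda)>0$. So some map $V(F)\to V$ sends every edge to an edge of $\Lambda$ and every non-edge to a pair of distinct vertices that are non-adjacent in $\Gamma$. Such a map is injective, and its image is the required copy.
\end{proof}

All non-edges of $G\vee K_j$ lie inside $V(G)$, and $G$ is an induced subgraph of $G\vee K_j$. The two lemmas therefore combine to give the following statement.

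\begin{corollary}\label{cor:clique}
Let $k\ge2$ and $0<\alpha<1$. Suppose that $t(K_{2k},\Lambda)\ge\alpha^{2k}$ and that $\Gamma$ is $(p,\lambda)$-quasirandom with $0\le p\le1/2$ and $\lambda\le\alpha^4/(k^24^k)$. Then $\Lambda$ contains a $\Gamma$-induced copy of every graph on $k$ vertices.
\end{corollary}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We will show that if color $0$ contains no induced copy of $H$, then the other colors together are dense on every large set. We first explain why this is enough.

\begin{definition}
The graph $\Lambda$ is $(\rho,d)$-dense if every $U\subseteq V$ with $|U|\ge\rho N$ spans at least $d|U|^2/2$ edges of $\Lambda$.
\end{definition}

The next lemma is a counting form of the argument of Erd\H{o}s and Szekeres \cite{ES}. Statements of this kind are well known, and we include the proof for the sake of the bounds.

\begin{lemma}\label{lem:ES}
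Let $r\ge1$, $m\ge2$, $0<d\le1$ and $\beta=d/(2r)$. If $\Lambda$ is $(\beta^{rm},d)$-dense, then every $r$-coloring of $\Lambda$ has a color class $\Lambda_c$ with
\[
t(K_m,\Lambda_c)\ge\beta^{rm(m+1)}.
\]
\end{lemma}

\begin{proof}
Call $x\in U$ \emph{good for $U$} if it has at least $d|U|/2$ neighbors in $U$ in the graph $\Lambda$. If $|U|\ge\beta^{rm}N$, then the degrees in $\Lambda[U]$ sum to at least $d|U|^2$. The vertices that are not good contribute at most $d|U|^2/2$ to this sum, so at least $d|U|/2\ge\beta|U|$ vertices are good.

Start with $U_1=V$. For $i=1,\dots,rm$, choose $x_i$ uniformly at random among the vertices that are good for $U_i$. Let $c_i$ be a most frequent color on the edges from $x_i$ to $U_i$, and let $U_{i+1}$ be the set of vertices of $U_i$ joined to $x_i$ in color $c_i$. By induction $|U_i|\ge\beta^{i-1}N$. Thus the process is well defined, and each $x_i$ is chosen from at least $\beta^{rm}N$ vertices. For $i<j$ the pair $x_ix_j$ is an edge of color $c_i$.

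Some value of the sequence $(c_1,\dots,c_{rm})$ has probability at least $r^{-rm}\ge\beta^{rm}$. In this value some color $c$ occurs at $m$ positions $i_1<\dots<i_m$. Hence $(x_{i_1},\dots,x_{i_m})$ is an ordered clique of $\Lambda_c$ with probability at least $\beta^{rm}$. On the other hand, conditioning on the past at each of these positions gives
\[
\PP(x_{i_1}=v_1,\dots,x_{i_m}=v_m)\le(\beta^{rm}N)^{-m}
\]
for all $v_1,\dots,v_m\in V$. So $\Lambda_c$ has at least $\beta^{rm}(\beta^{rm}N)^m$ ordered cliques of size $m$.
\end{proof}

\begin{lemma}\label{lem:dense}
Let $k\ge2$, $r\ge1$, $0<d\le1$ and $\beta=d/(2r)$. Suppose that $\Gamma$ is $(p,\beta^{14rk})$-quasirandom with $0\le p\le1/2$, and that $\Lambda$ is $(\beta^{2rk},d)$-dense. Then in every $r$-coloring of $\Lambda$ some color class contains a $\Gamma$-induced copy of every graph on $k$ vertices.
\end{lemma}

\begin{proof}
Lemma \ref{lem:ES} with $m=2k$ gives a color class with $t(K_{2k},\Lambda_c)\ge\alpha^{2k}$, where $\alpha=\beta^{r(2k+1)}$. Since $k\ge2$ we have $\alpha^4\ge\beta^{10rk}$, and since $\beta\le1/2$ we have $k^24^k\le16^k\le\beta^{-4rk}$. Thus $\beta^{14rk}\le\alpha^4/(k^24^k)$, and Corollary \ref{cor:clique} applies to $\Lambda_c$.
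\end{proof}

We now construct the host. Let $H$ have $n$ vertices. By Bertrand's postulate there is a prime $s$ with $2n<s<4n$, and we identify $V(H)$ with a subset of $\F_s$. Let $q$ be a power of $s$, to be chosen later, and let $\Tr\colon\F_q\to\F_s$ be the trace. Put
\[
V=\F_q^2,\qquad N=q^2,\qquad\eta=2q^{-1/2}.
\]
By a \emph{line} we mean a set $\{(x,ax+b):x\in\F_q\}$ with $a,b\in\F_q$, and $a$ is its \emph{slope}. Every point lies on $q$ lines. Two distinct points lie on exactly one common line if their first coordinates differ, and on none otherwise. The \emph{label} of a point $(x,y)$ on a line of slope $a$ through it is $\Tr(a^2x)$.

\begin{definition}
Two distinct points of $V$ are adjacent in the graph $\Gamma(H,q)$ if they lie on a common line and their labels on this line are adjacent vertices of $H$.
\end{definition}

For $i,j\in\F_s$ let $W^{(i,j)}(P,Q)=1$ if $P$ and $Q$ are distinct points of a line on which $P$ has label $i$ and $Q$ has label $j$, and let $W^{(i,j)}(P,Q)=0$ otherwise. Apart from the pairs with equal first coordinates, these kernels describe an $s$-colored complete digraph, and
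\begin{equation}\label{eq:shadow}
A_{\Gamma(H,q)}=\sum_{(i,j)\,:\,ij\in E(H)}W^{(i,j)}.
\end{equation}
Both properties that we need from the host follow from the fact that this colored digraph is close to the uniform one.

\begin{lemma}\label{lem:labels}
For all $i,j\in\F_s$ we have $\|W^{(i,j)}-s^{-2}\|_\square\le\eta$.
\end{lemma}

\begin{proof}
Let $\omega$ be a primitive complex $s$th root of unity. Then $\psi(z)=\omega^{\Tr(z)}$ is a nontrivial additive character of $\F_q$. For $\mu,\nu\in\F_s$ and points $P=(x,y)$ and $Q=(x',y')$, put
\[
X_{\mu,\nu}(P,Q)=\psi\left(\frac{(y-y')^2}{(x-x')^2}\,(\mu x+\nu x')\right)\quad\text{if }x\ne x',
\]
and put $X_{\mu,\nu}(P,Q)=0$ if $x=x'$. The trace is $\F_s$-linear, so orthogonality of characters gives
\begin{equation}\label{eq:fourier}
W^{(i,j)}-s^{-2}=s^{-2}(X_{0,0}-1)+s^{-2}\sum_{(\mu,\nu)\ne(0,0)}\omega^{-\mu i-\nu j}X_{\mu,\nu}.
\end{equation}
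Fix $S,T\subseteq V$. There are $q^3$ pairs $(P,Q)$ with $x=x'$, so the sum of $X_{0,0}-1$ over $S\times T$ has absolute value at most $q^3$.

Let $(\mu,\nu)\ne(0,0)$, and split $X_{\mu,\nu}$ into $q^2$ blocks of size $q\times q$ according to $(x,x')$. The blocks with $x=x'$ vanish. There are $q$ blocks with $\mu x+\nu x'=0$, and together they contribute at most $q^3$ in absolute value to the sum over $S\times T$. Every other block has entries
\[
\psi(\kappa(y-y')^2)=\psi(\kappa y^2)\,\psi(-2\kappa yy')\,\psi(\kappa y'^2)
\]
for some $\kappa\ne0$. As $q$ is odd, the rows of such a block are orthogonal and have length $\sqrt q$. Its operator norm is therefore $\sqrt q$, and its sum over any rectangle has absolute value at most $q^{3/2}$. Altogether
\[
\Big|\sum_{P\in S,\,Q\in T}X_{\mu,\nu}(P,Q)\Big|\le q^3+q^{7/2}\le\eta N^2.
\]
The right side of \eqref{eq:fourier} is an average of $s^2$ terms that all obey this bound, and the lemma follows.
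\end{proof}

\begin{lemma}\label{lem:noH}
Suppose that a coloring of $\Gamma(H,q)$ has no induced copy of $H$ in color $0$. Then the graph $\Lambda$ formed by the edges of all other colors is $(\rho,d)$-dense, where $\rho=8\sqrt{s^3\eta}$ and $d=1/(2s^2)$.
\end{lemma}

\begin{proof}
Fix $U\subseteq V$ with $|U|\ge\rho N$. For a line $\ell$ and $i\in\F_s$, let $u_i(\ell)$ be the number of points of $U\cap\ell$ that have label $i$ on $\ell$. Put $w(\ell)=\min_iu_i(\ell)$. We view $u_i$ and $w$ as vectors indexed by the lines, with the standard inner product and the Euclidean norm.

We claim that $U\cap\ell$ spans at least $w(\ell)^2$ edges of $\Lambda$. We may assume that $w(\ell)>0$. For each $i\in V(H)$ choose, independently and uniformly, a point of $U\cap\ell$ with label $i$. The chosen points induce a copy of $H$ in the host, so they always span an edge of $\Lambda$. Any given edge is spanned with probability at most $w(\ell)^{-2}$, which proves the claim. Distinct lines share no pair of points, so
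\begin{equation}\label{eq:edges}
e(\Lambda[U])\ge\|w\|^2.
\end{equation}

It remains to bound $\|w\|$ from below. Counting ordered pairs of points on lines gives
\[
\langle u_i,u_j\rangle=\sum_{P,Q\in U}W^{(i,j)}(P,Q)+\mathbf 1_{\{i=j\}}\sum_\ell u_i(\ell).
\]
By Lemma \ref{lem:labels}, the first term is within $\eta N^2$ of $|U|^2/s^2$. The second lies between $0$ and $q|U|\le\eta N^2$. Consequently
\[
\|u_0\|\ge\frac{|U|}s-\sqrt\eta\,N
\qquad\text{and}\qquad
\|u_0-u_i\|^2\le6\eta N^2\quad\text{for every }i.
\]
For every line we have $(u_0(\ell)-w(\ell))^2\le\sum_i(u_0(\ell)-u_i(\ell))^2$. Hence $\|u_0-w\|^2\le6s\eta N^2$, and the triangle inequality gives
\[
\|w\|\ge\frac{|U|}s-(1+\sqrt{6s})\sqrt\eta\,N\ge\frac{|U|}s-4\sqrt{s\eta}\,N\ge\frac{|U|}{2s}.
\]
By \eqref{eq:edges}, the set $U$ spans at least $|U|^2/(4s^2)=d|U|^2/2$ edges of $\Lambda$.
\end{proof}

All that is left is to choose $q$.

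\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $d=1/(2s^2)$ and $\beta=d/(2r)=1/(4rs^2)$. Let $q$ be the least power of $s$ with $q\ge\beta^{-30rk}$, and let $\Gamma=\Gamma(H,q)$. Then $\eta\le2\beta^{15rk}$ and
\[
\beta^{-60rk}\le N\le s^2\beta^{-60rk}\le\beta^{-61rk}\le(64rn^2)^{61rk}.
\]

Let $p=2e(H)/s^2\le1/4$. By \eqref{eq:shadow} and Lemma \ref{lem:labels},
\[
\|A_\Gamma-p\|_\square\le n^2\eta\le2n^2\beta^{15rk}\le\beta^{14rk},
\]
so $\Gamma$ is $(p,\beta^{14rk})$-quasirandom.

Consider a coloring of $\Gamma$ that has no induced copy of $H$ in color $0$, and let $\Lambda$ be the union of the colors $1,\dots,r$. By Lemma \ref{lem:noH}, the graph $\Lambda$ is $(\rho,d)$-dense. Since $128s^3\le\beta^{-3}$, we have
\[
\rho^2=64s^3\eta\le128s^3\beta^{15rk}\le\beta^{15rk-3}\le\beta^{4rk}.
\]
Thus $\Lambda$ is $(\beta^{2rk},d)$-dense. By Lemma \ref{lem:dense}, one of the colors $1,\dots,r$ contains an induced copy of every graph on $k$ vertices. For $r=1$ the order of $\Gamma$ is at most $(64n^2)^{61k}=(8n)^{122k}$.
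\end{proof}

\begin{remark}
One could replace Section \ref{sec:count} by the usual counting lemma, whose error is additive. The cut norm would then have to be smaller than the clique density itself, and the exponent in Theorem \ref{thm:main} would be of order $k^2$. Stability is what brings it down to the optimal order $k$.
\end{remark}

\section{The diagonal case}\label{sec:diag}

When all target graphs have $k$ vertices, no color needs separate treatment, and Lemma \ref{lem:dense} can be applied to the whole host. Recall that for a prime power $N\equiv1\pmod4$, the Paley graph on $\F_N$ joins $x$ and $y$ when $x-y$ is a nonzero square.

\begin{proof}[Proof of Theorem \ref{thm:paley}]
Put $d=1/4$ and $\beta=d/(2r)=1/(8r)$, so that $\Gamma$ is $(1/2,\beta^{14rk})$-quasirandom. If $|U|\ge\beta^{2rk}N$, then
\[
2e(\Gamma[U])\ge\frac{|U|^2}2-\beta^{14rk}N^2\ge\Big(\frac12-\beta^{10rk}\Big)|U|^2\ge d|U|^2.
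\]
Hence $\Gamma$ is $(\beta^{2rk},d)$-dense, and Lemma \ref{lem:dense} with $\Lambda=\Gamma$ gives the first assertion.

Now let $\Gamma$ be the Paley graph of order $N$. Let $J$ be the all-ones matrix, and let $Y(x,y)$ be the quadratic character of $x-y$. Then $A_\Gamma=(J-I+Y)/2$, and the classical identity $YY^{\top}=NI-J$ shows that $Y$ has operator norm $\sqrt N$. Therefore
\[
\|A_\Gamma-1/2\|_\square\le\frac{\sqrt N+1}{2N}\le N^{-1/2}.
\]
If $N\ge(8r)^{28rk}$, then $\Gamma$ is $(1/2,(8r)^{-14rk})$-quasirandom, as required.
\end{proof}

\section{Further research}\label{sec:further}

We have not optimized the constants. For graphs $G$ and $H$ on $k$ and $n$ vertices with $2\le k\le n$, our two theorems give $\Rind(G,H)\le\min\{n^{Ck},2^{Cn}\}$ for an absolute constant $C$. This is polynomial in the Erd\H{o}s--Szekeres bound $\binom{k+n-2}{k-1}$ when $n=O(k)$, and also when $n\ge k^{1+\varepsilon}$ for a fixed $\varepsilon>0$. We do not know whether such a relation holds between these two ranges.

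The exponent in Theorem \ref{thm:main} has the right order for cliques, but not for every graph $G$, as the case of trees shows. It would be interesting to decide whether $\Rind(G,H)\le C_G\,n^{O(d)}$ holds for every $d$-degenerate graph $G$.

\begin{thebibliography}{99}

\bibitem{ALWZ} R. Alweiss, S. Lovett, K. Wu, and J. Zhang. Improved bounds for the sunflower lemma. \emph{Ann. of Math.} 194 (2021), 795--815.

\bibitem{ACDFM} L. Arag\~ao, M. Campos, G. Dahia, R. Filipe, and J. P. Marciano. An exponential upper bound for induced Ramsey numbers. arXiv preprint, 2025.

\bibitem{BR} J. I. Brown and V. R\"odl. A Ramsey type problem concerning vertex colourings. \emph{J. Combin. Theory Ser. B} 52 (1991), 45--52.

\bibitem{CFS} D. Conlon, J. Fox, and B. Sudakov. On two problems in graph Ramsey theory. \emph{Combinatorica} 32 (2012), 513--535.

\bibitem{D} W. Deuber. Generalizations of Ramsey's theorem. In \emph{Infinite and Finite Sets}, Colloq. Math. Soc. J\'anos Bolyai 10, North-Holland, 1975, 323--332.

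\bibitem{EHP} P. Erd\H{o}s, A. Hajnal, and L. P\'osa. Strong embeddings of graphs into colored graphs. In \emph{Infinite and Finite Sets}, Colloq. Math. Soc. J\'anos Bolyai 10, North-Holland, 1975, 585--595.

\bibitem{ES} P. Erd\H{o}s and G. Szekeres. A combinatorial problem in geometry. \emph{Compositio Math.} 2 (1935), 463--470.

\bibitem{FS} J. Fox and B. Sudakov. Induced Ramsey-type theorems. \emph{Adv. Math.} 219 (2008), 1771--1800.

\bibitem{FK} A. Frieze and R. Kannan. Quick approximation to matrices and applications. \emph{Combinatorica} 19 (1999), 175--220.

\bibitem{KM} M. Karpinski and R. Mark\'o. Complexity of nondeterministic graph parameter testing. arXiv preprint, 2014.

\bibitem{KPR} Y. Kohayakawa, H. J. Pr\"omel, and V. R\"odl. Induced Ramsey numbers. \emph{Combinatorica} 18 (1998), 373--404.

\bibitem{LV} L. Lov\'asz and K. Vesztergombi. Non-deterministic graph property testing. \emph{Combin. Probab. Comput.} 22 (2013), 749--762.

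\bibitem{Ro} V. R\"odl. \emph{The dimension of a graph and generalized Ramsey theorems}. Master's thesis, Charles University, Prague, 1973.

\bibitem{Sp} J. Spencer. Asymptotic lower bounds for Ramsey functions. \emph{Discrete Math.} 20 (1977), 69--76.

\end{thebibliography}

\end{document}
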